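\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\row}{\mathrm{row}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Singular Brascamp-Lieb integrals in the full range]{Trilinear singular Brascamp-Lieb integrals\\ in the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every trilinear singular Brascamp-Lieb form of H\"older type is bounded for all $1<p_1,p_2,p_3<\infty$ with $1/p_1+1/p_2+1/p_3=1$. This was conjectured by Becker, Durcik and Lin, and it turns their classification into a characterization of the bounded forms. The bounds are uniform over all higher dimensional bilinear Hilbert transforms, degenerate or not. They follow from an estimate for the triangular form with a general Calder\'on-Zygmund kernel in any dimension. For the triangular Hilbert transform, this extends the recent estimate of OpenAI from the point $(3,3,3)$ to the whole open triangle of exponents, which is optimal.
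\end{abstract}

\maketitle

\section{Introduction}

We study Lebesgue space estimates for the forms
\begin{equation}\label{eq bht}
\Lambda_{A_1,A_2}(K,f_1,f_2,f_3)=\int_{\R^n}\int_{\R^d}f_1(x+A_1t)f_2(x+A_2t)f_3(x)K(t)\,dt\,dx\,,
\end{equation}
where $A_1,A_2:\R^d\to\R^n$ are linear maps and $K$ is a Calder\'on-Zygmund kernel. The first nontrivial example is the bilinear Hilbert transform, with $n=d=1$, which was bounded by Lacey and Thiele \cite{LT1,LT2}. In higher dimensions the pair $(A_1,A_2)$ can degenerate in many ways. The cases with $n=d=2$ were sorted by Demeter and Thiele \cite{DT}, and bounded by them and by Kova\v c \cite{Kov}. Becker, Durcik and Lin \cite{BDL} classified all trilinear singular Brascamp-Lieb forms. They determined the bounded ones at all finite exponents outside the H\"older scaling. At H\"older exponents they found a necessary condition and conjectured that it is sufficient \cite[Conjecture~1]{BDL}.

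In this paper we prove that conjecture, in Theorem \ref{thm char}. It follows from a bound for \eqref{eq bht} that is uniform in $A_1,A_2$, Theorem \ref{thm uniform}. This is in turn a consequence of a bound for a single form in each dimension, Theorem \ref{thm tri}. Earlier results are discussed in Section \ref{subsec lit}, and the method and its sources in Section \ref{subsec method}.

\subsection{Singular Brascamp-Lieb forms}
We use the terminology of \cite{BDL}, and the normalization $\widehat f(\xi)=\int e^{-2\pi \mathrm i x\cdot\xi}f(x)\,dx$.

\begin{definition}
An \emph{$l$-Calder\'on-Zygmund kernel} on a Euclidean space is a tempered distribution $K$ whose Fourier transform is a function with
\begin{equation}\label{eq cz}
|\partial^\alpha\widehat K(\xi)|\le|\xi|^{-|\alpha|}\,,\qquad \xi\ne0,\quad|\alpha|\le l\,.
\end{equation}
\end{definition}

\begin{definition}
A \emph{datum} $\mathbf H$ consists of Euclidean spaces $H,H_0,\dots,H_3$ and linear surjections $\Pi_i:H\to H_i$. Its form is
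\[
\Lambda_{\mathbf H}(K,f_1,f_2,f_3)=\int_Hf_1(\Pi_1x)f_2(\Pi_2x)f_3(\Pi_3x)K(\Pi_0x)\,dx\,.
\]
Let $\mathbf p=(p_1,p_2,p_3)$. The datum is \emph{$\mathbf p$-bounded} if, for some $l$ and $C$, we have $|\Lambda_{\mathbf H}(K,f_1,f_2,f_3)|\le C\prod_j\|f_j\|_{p_j}$ for all $l$-Calder\'on-Zygmund kernels $K$ on $H_0$ and all Schwartz functions $f_j$. We call $\mathbf p$ a \emph{H\"older triple} if $1<p_j<\infty$ for all $j$ and $\sum_j1/p_j=1$.
\end{definition}

The integral is a pairing of a tempered distribution with a Schwartz function provided that
\begin{equation}\label{eq proper}
\ker\Pi_1\cap\ker\Pi_2\cap\ker\Pi_3=\{0\}\,.
\end{equation}
If \eqref{eq proper} fails, then we only admit integrable kernels. The same convention applies to \eqref{eq bht}.

\subsection{Bounds for forms of H\"older type}

\begin{theorem}\label{thm uniform}
Let $d\ge1$ and let $\mathbf p$ be a H\"older triple. There is a constant $C=C(d,\mathbf p)$ such that for all $n$, all linear maps $A_1,A_2:\R^d\to\R^n$, all $(3d+1)$-Calder\'on-Zygmund kernels $K$ and all Schwartz functions $f_j$
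\[
|\Lambda_{A_1,A_2}(K,f_1,f_2,f_3)|\le C\|f_1\|_{p_1}\|f_2\|_{p_2}\|f_3\|_{p_3}\,.
\]
\end{theorem}

\begin{theorem}\label{thm char}
Let $\mathbf p$ be a H\"older triple. A datum $\mathbf H$ is $\mathbf p$-bounded if and only if
\begin{equation}\label{eq compl}
H=\ker\Pi_0\oplus\ker\Pi_i\,,\qquad i=1,2,3\,.
\end{equation}
In particular, \cite[Conjecture 1]{BDL} is true: every datum associated with a direct sum of the modules $\mathbf N_n$, $\mathbf J^{(i)}_n$, $\mathbf C_n$, $\mathbf T_n$ of \cite{BDL} is $\mathbf p$-bounded for every H\"older triple $\mathbf p$.
\end{theorem}

The necessity of \eqref{eq compl} is \cite[Lemma 2.2]{BDL}, and our contribution is its sufficiency.

The classification theorem \cite[Theorem 1.15]{BDL} states that a $\mathbf p$-bounded datum with $1\le p_j<\infty$ and $H_1,H_2,H_3\ne\{0\}$ falls into one of four explicit cases: bilinear H\"older, Young, Loomis-Whitney, or H\"older type. In the first three cases boundedness is \cite[Theorem 1.16]{BDL}. The fourth case consists of the H\"older triples and the direct sums in Theorem \ref{thm char}. Thus the classification becomes an equivalence.

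\begin{corollary}
Let $1\le p_1,p_2,p_3<\infty$, and let $\mathbf H$ satisfy \eqref{eq proper} and $H_1,H_2,H_3\ne\{0\}$. Then $\mathbf H$ is $\mathbf p$-bounded if and only if one of the four cases of \cite[Theorem 1.15]{BDL} holds.
\end{corollary}

\subsection{The triangular form}
For functions $F_1,F_2,F_3$ on $\R^d\times\R^d$ put
\[
\Lambda_\triangle(K,F_1,F_2,F_3)=\int_{\R^{3d}}F_1(x_1,x_2)F_2(x_2,x_3)F_3(x_3,x_1)K(x_1+x_2+x_3)\,dx\,.
\]
In the notation of \cite{BDL} this is the form of $\mathbf T_1^{\oplus d}$. For $d=1$ and $K=\mathrm{p.v.}\,1/x$ it is the triangular Hilbert transform.

\begin{theorem}\label{thm tri}
Let $d\ge1$ and let $\mathbf p$ be a H\"older triple. There is a constant $C=C(d,\mathbf p)$ such that for all $(3d+1)$-Calder\'on-Zygmund kernels $K$ on $\R^d$ and all Schwartz functions $F_j$
\[
|\Lambda_\triangle(K,F_1,F_2,F_3)|\le C\|F_1\|_{p_1}\|F_2\|_{p_2}\|F_3\|_{p_3}\,.
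\]
\end{theorem}

\begin{rem}
It is known that the estimate fails if one exponent is infinite, see \cite{Lin}. For example, let $d=1$, $K=\mathrm{p.v.}\,1/x$, and take smoothed versions of
\[
F_1=\sgn(x_1+x_2)\mathbf 1_{[-r,r]^2}\,,\qquad F_2=\mathbf 1_{[0,r]\times[0,1]}\,,\qquad F_3=\mathbf 1_{[0,1]\times[-r,0]}\,.
\]
The form is $\int_0^r(r-u)\log\frac{u+1}{|u-1|}\,du\sim2r\log r$, whereas $\|F_1\|_\infty\|F_2\|_p\|F_3\|_{p'}=r$. Scaling forces $\sum_j 1/p_j=1$. Hence the triangular Hilbert transform is bounded at $\mathbf p\in[1,\infty]^3$ exactly when $\mathbf p$ is a H\"older triple.
\end{rem}

\subsection{Earlier boundedness results}\label{subsec lit}

\subsubsection{Time-frequency analysis}
Direct sums of the modules $\mathbf N_n$ and $\mathbf C_n$ are bounded when all $p_j>2$ by \cite[Theorem 1.21]{BDL}, which rests on work of Fraccaroli, Saari and Thiele \cite{FST}. The degenerate cases $\mathbf J^{(i)}_2$ and $\mathbf N_1\oplus\mathbf J_1^{(i)}$ were treated in \cite{DT}. Bounds that are uniform in $A_1,A_2$ were proved by Uraltsev and Warchalski \cite{UW} for $n=d=1$ in the full range. In higher dimensions they were proved in \cite{FST} for $p_j>2$ under a quasiconformality assumption. Some individual forms, such as the bilinear Hilbert transform, satisfy further estimates beyond the H\"older triples. We do not recover those.

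\subsubsection{Twisted techniques}
The twisted paraproduct was bounded by Kova\v c \cite{Kov}, with the range extended through the fiberwise decomposition of Bernicot \cite{Ber}. The modules $(\mathbf J_1^{(1)}\oplus\mathbf J_1^{(2)}\oplus\mathbf J_1^{(3)}\oplus\mathbf C_1)^{\oplus n}$ are covered by \cite[Theorem 1.22]{BDL} when all $p_j>2$. Lowering these exponents is posed there as a problem, which Theorem \ref{thm char} solves.

\subsubsection{The triangular Hilbert transform}
Kova\v c, Thiele and Zorin-Kranich \cite{KTZ} bounded a dyadic model in which one function has a special form. Bounds that grow with the number of scales are in \cite{ZK,DKST,DKT}, and averages over directions are treated in \cite{DR,LS}. The first bound for the transform itself was recently obtained by OpenAI \cite{OA1}, at $\mathbf p=(3,3,3)$. This is the work closest to ours. The papers \cite{OA1,OA2} also prove maximal and variational estimates at that point, which we do not address. They concern $d=1$ and this one triple of exponents, and we know of no earlier bound for the triangular Hilbert transform at any other triple.

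\subsection{Comparison of methods}\label{subsec method}
We take our framework from \cite{OA1,OA2}. There the functions are regarded as matrices with Gaussian weights, and a trace function of the two matrices meeting at a vertex of the triangle is followed along the heat flow. We also borrow from these papers:
\begin{itemize}
\item the integration by parts in the centers of the Gaussians, and the comparison of Hessians and of weights by operator monotonicity;
\item the ordering of a cyclic trace by its largest singular value;
\item the entrywise estimate for the jumps of the energy when a function changes with the scale.
\end{itemize}
The cyclic trace appears earlier in \cite{KTZ}, and Gaussian telescoping in \cite{Dur}. We prove all that we need from this framework.

The energy in \cite{OA1} is the cube of a Schatten $3$-norm, and its homogeneity matches the exponent $3$. To reach all exponents we must instead show that the form is essentially bounded by the measure of the smallest of the three supports. This takes three further steps.

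First, a stopping time along rows and columns, in the spirit of \cite{Ber}, converts smallness of the support of $F_1$ into smallness of the \emph{operator norm} of its matrix. Second, we use energies that grow linearly at infinity, one for each size of singular values. Third, and most importantly, we prove a square function estimate in which the matrix of $F_1$ is measured essentially by its operator norm, although its rank can be very large (Proposition \ref{prop sq}). For this we use energies that vanish to high order at zero, so that the many small singular values cost almost nothing. These energies only control perturbed versions of the desired quantity, and we remove the perturbation by Richardson extrapolation.

Throughout, $C$ denotes constants that depend only on $d$ and on $\mathbf p$, $\varepsilon$ or $q$ where these occur.

\section{Transference: Proof of Theorem \ref{thm uniform} and Theorem \ref{thm char}}

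We first fix a truncation of the kernel. Choose a smooth radial function $\varphi\ge0$ supported in $\{1/2\le|\xi|\le2\}$ with $\int_0^\infty\varphi(\sqrt s\,\xi)\,\frac{ds}s=1$ for $\xi\ne0$. For a $(3d+1)$-Calder\'on-Zygmund kernel $K$ and $\nu\in\mathbb N$ put
\[
\widehat{K^s}(\xi)=\widehat K(\xi)\varphi(\sqrt s\,\xi)\,,\qquad K_\nu=\int_{4^{-\nu}}^{4^\nu}K^s\,\frac{ds}s\,.
\]
By \eqref{eq cz} and integration by parts,
\begin{equation}\label{eq Ks}
|K^s(x)|\le Cs^{-d/2}(1+|x|/\sqrt s)^{-3d-1}\,.
\end{equation}
So $K_\nu$ is integrable. Moreover, $K_\nu/C$ satisfies \eqref{eq cz} for all $\nu$, and $K_\nu\to K$ as tempered distributions. For integrable kernels and H\"older triples, H\"older's inequality gives
\begin{equation}\label{eq trivial}
|\Lambda_\triangle(K,F_1,F_2,F_3)|\le\|K\|_1\prod_j\|F_j\|_{p_j}\,.
\end{equation}

The next argument is a form of Calder\'on's transference principle \cite{Cal}, compare \cite{KTZ}.

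\begin{proof}[Proof of Theorem \ref{thm uniform}, given Theorem \ref{thm tri}]
By passing to $K_\nu$ we may assume that $K$ is integrable. By \eqref{eq trivial} and density, Theorem \ref{thm tri} then holds for all $F_j\in L^{p_j}$. Put $A_3=0$ and read indices modulo $3$. For $z\in\R^n$ and $r>0$ let
\[
F_j^z(x_j,x_{j+1})=f_j\big(z+(A_j-A_{j+1})x_j+(A_j-A_{j+2})x_{j+1}\big)\mathbf 1_{[-r,r]^{2d}}(x_j,x_{j+1})\,.
\]
With $t=x_1+x_2+x_3$ and $x=z-A_2x_1-A_3x_2-A_1x_3$, the argument of $f_j$ equals $x+A_jt$. Hence
\[
\int_{\R^n}\Lambda_\triangle(K,F_1^z,F_2^z,F_3^z)\,dz=\int_{\R^d}\int_{\R^n}\prod_jf_j(x+A_jt)\,K(t)\,v_r(t)\,dx\,dt\,,
\]
where $v_r(t)$ is the measure of the set of $(x_1,x_2)$ with $x_1,x_2,t-x_1-x_2\in[-r,r]^d$. By Theorem \ref{thm tri} and H\"older's inequality in $z$, the left side is bounded by $C(2r)^{2d}\prod_j\|f_j\|_{p_j}$. As $r\to\infty$, the functions $r^{-2d}v_r$ converge boundedly to $3^d$. The theorem follows by dominated convergence.
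\end{proof}

\begin{proof}[Proof of Theorem \ref{thm char}]
Necessity is \cite[Lemma 2.2]{BDL}. Its proof uses only the kernel $\delta$, which can be approximated by Gaussians if integrable kernels are required.

Assume \eqref{eq compl}. Then $(x,t)=(\Pi_3,\Pi_0)$ are coordinates on $H$, and $\Pi_i$ restricts to an isomorphism $\ker\Pi_0\to H_i$. Thus $\Pi_i(x,t)=S_i(x+A_it)$ for $i=1,2$, with invertible $S_i$. So $\Lambda_{\mathbf H}(K,f_1,f_2,f_3)$ is a constant multiple of $\Lambda_{A_1,A_2}(K,f_1\circ S_1,f_2\circ S_2,f_3)$, and Theorem \ref{thm uniform} applies. If $H_0$ or $H_3$ is trivial, H\"older's inequality suffices.

Finally, the modules $\mathbf N_n,\mathbf J_n^{(i)},\mathbf C_n,\mathbf T_n$ are defined in \cite[Appendix A]{BDL} by block matrices for which $\Pi_0(x,t)=t$ and $\Pi_i(x,t)=x+B_it$ with certain matrices $B_i$. They therefore satisfy \eqref{eq compl}, and so do their direct sums.
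\end{proof}

\section{A fiberwise stopping time: Proof of Theorem \ref{thm tri}}

It suffices to prove Theorem \ref{thm tri} for the kernels $K_\nu$, uniformly in $\nu$. We fix $\nu$ and write $\Lambda=\Lambda_\triangle(K_\nu,\cdot,\cdot,\cdot)$. This form is invariant under cyclic permutations of the functions.

\subsection{Reduction to a restricted estimate}

\begin{proposition}\label{prop res}
Let $\varepsilon>0$, $\lambda\ge1$ and $0<m_1\le m_2,m_3$, and put $R=2\max(m_2,m_3)/m_1$. For every $E_1\subset\R^{2d}$ with $|E_1|\le m_1$ there are sets $\Omega_2,\Omega_3$ with $|\Omega_j|\le3^dm_j/\lambda$ such that the following holds. If $|E_j|\le m_j$ and $E_j\cap\Omega_j=\emptyset$ for $j=2,3$, and if $|F_j|\le\mathbf 1_{E_j}$ for $j=1,2,3$, then
\[
|\Lambda(F_1,F_2,F_3)|\le C\lambda R^\varepsilon m_1\,.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm tri}, given Proposition \ref{prop res}]
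Let $\theta_j>0$ with $\sum_j\theta_j=1$, and put $\varepsilon=\min_j\theta_j$. Let $\mathcal C$ be the least constant such that
\begin{equation}\label{eq restricted}
|\Lambda(F_1,F_2,F_3)|\le\mathcal C\prod_jm_j^{\theta_j}\quad\text{whenever }|F_j|\le\mathbf 1_{E_j},\ |E_j|\le m_j\,.
\end{equation}
It is finite by \eqref{eq trivial}. Given such functions, we may relabel cyclically so that $m_1$ is minimal. Then $R^\varepsilon m_1\le2\prod_jm_j^{\theta_j}$. We split
\[
\Lambda(F_1,F_2,F_3)=\Lambda(F_1,F_2\mathbf 1_{\Omega_2^c},F_3\mathbf 1_{\Omega_3^c})+\Lambda(F_1,F_2\mathbf 1_{\Omega_2},F_3)+\Lambda(F_1,F_2\mathbf 1_{\Omega_2^c},F_3\mathbf 1_{\Omega_3})\,.
\]
For $\lambda\ge3^d$, Proposition \ref{prop res} and \eqref{eq restricted} give $\mathcal C\le C\lambda+2(3^d/\lambda)^\varepsilon\mathcal C$. Taking $\lambda$ large, we bound $\mathcal C$ in terms of $d$ and $\varepsilon$ only.

The rest is a standard interpolation. Fix $0<\eta<\min_j1/p_j$. Apply \eqref{eq restricted} with $\theta$ obtained from $(1/p_j)_j$ by adding $\eta$ at the smallest $m_j$ and subtracting $\eta$ at the largest. This gives the bound $C(\min_j m_j/\max_j m_j)^\eta\prod_jm_j^{1/p_j}$.

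Now let $F_j\in L^{p_j}$, with decreasing rearrangement $F_j^\downarrow$. Decompose $F_j$ according to the sets $\{F_j^\downarrow(2^{k+1})<|F_j|\le F_j^\downarrow(2^k)\}$, which have measure at most $2^{k+1}$. With $a_{j,k}=2^{k/p_j}F_j^\downarrow(2^k)$ we obtain
\[
|\Lambda(F_1,F_2,F_3)|\le C\sum_{k_1,k_2,k_3\in\Z}2^{-\eta(\max_j k_j-\min_j k_j)}a_{1,k_1}a_{2,k_2}a_{3,k_3}\,.
\]
We have $\sum_ka_{j,k}^{p_j}\le2\|F_j\|_{p_j}^{p_j}$. It remains to apply H\"older's inequality for fixed $k_2-k_1$ and $k_3-k_1$, and to sum over these differences.
\end{proof}

\subsection{The model form}
Let $g_s(x)=(2\pi s)^{-d/2}e^{-|x|^2/2s}$ and $\chi_{i,s}=\sqrt s\,\partial_ig_s$. For $z\in\R^d$ let
\[
\Sigma_z=\{y\in(\R^d)^3:y_1+y_2+y_3=z\}\,,\qquad \Sigma=\Sigma_0\,,
\]
with the measure $dy=dy_1dy_2=dy_2dy_3=dy_3dy_1$. For $s>0$ let $k(s)$ be the integer $k$ with $4^k\le s<4^{k+1}$. Fix $\gamma=\gamma(d)\in(0,1]$ such that
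\begin{equation}\label{eq gamma}
\gamma\sum_Q|Q|\sup_{x\in Q}g_s(x-z)\le\frac12\qquad\text{for all }z\in\R^d,\ k\in\Z,\ s\ge4^k\,,
\end{equation}
where the sum is over the dyadic cubes of side length $2^k$ in $\R^d$.

\begin{proposition}\label{prop model}
Let $\varepsilon,m>0$, $R\ge2$ and $0<b_2,b_3\le1$ with $b_2b_3\ge1/R$. Let $F_2$, $F_3$ and $F^k$, $k\in\Z$, be functions on $\R^{2d}$, with $F^k=0$ for all but finitely many $k$. Assume that
\begin{gather}
\|F_j\|_\infty\le b_j\,,\qquad\|F_j\|_2^2\le m\,,\qquad j=2,3\,,\label{eq H1}\\
\|F^k\|_\infty\le R\,,\qquad\sum_k\|F^k-F^{k-1}\|_1\le\frac m{b_2b_3}\,,\label{eq H2}
\end{gather}
and that for every $k$, every dyadic cube $Q$ of side length $2^k$ and almost every $x$
\begin{equation}\label{eq H3}
\frac1{|Q|}\int_Q|F^k(x',x)|\,dx'\le\gamma\frac{b_2}{b_3}\,,\qquad\frac1{|Q|}\int_Q|F^k(x,x')|\,dx'\le\gamma\frac{b_3}{b_2}\,.
\end{equation}
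Then for all $a\in\R^d$ and $1\le i\le d$
\begin{multline}\label{eq model}
\int_0^\infty\int_{\Sigma_{\sqrt sa}}\Big|\int_{\R^{3d}}F^{k(s)}(x_1,x_2)F_2(x_2,x_3)F_3(x_3,x_1)\prod_{v=1}^3\chi_{i,s}(x_v-y_v)\,dx\Big|\,dy\,\frac{ds}s\\
\le C(1+|a|)^{2d}R^\varepsilon m\,.
\end{multline}
\end{proposition}

We postpone the proof to Sections \ref{sec energy}--\ref{sec model}.

\begin{proof}[Proof of Proposition \ref{prop res}, given Proposition \ref{prop model}]
Put $b_j=(m_1/m_j)^{1/2}$ for $j=2,3$, so that $b_j\le1$ and $b_2b_3\ge1/R$.

\emph{The exceptional sets.} For a dyadic cube $Q\subset\R^d$, call $Q\times\{x_2\}$ heavy if $E_1$ has density greater than $\lambda b_2^2$ in it. Call $\{x_1\}\times Q$ heavy if $E_1$ has density greater than $\lambda b_3^2$ in it. Define
\begin{align*}
\Omega_2&=\{(x_2,x_3):-x_2-x_3\in3Q\text{ for some heavy }Q\times\{x_2\}\}\,,\\
\Omega_3&=\{(x_3,x_1):-x_3-x_1\in3Q\text{ for some heavy }\{x_1\}\times Q\}\,.
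\end{align*}
Almost every fiber of $E_1$ has finite measure. In such a fiber it suffices to consider maximal heavy cubes, which are disjoint. Hence $|\Omega_j|\le3^d|E_1|/(\lambda b_j^2)\le3^dm_j/\lambda$.

Let $\sigma(x_1,x_2)$ be the largest $k$ such that $(x_1,x_2)$ lies in a heavy set of either kind with $Q$ of side length $2^k$. Put $\sigma=-\infty$ if there is no such $k$. Then $\sigma<\infty$ almost everywhere. Since $F_j$ vanishes on $\Omega_j$ for $j=2,3$,
\begin{equation}\label{eq far}
F_2(x_2,x_3)F_3(x_3,x_1)\ne0\quad\Longrightarrow\quad|x_1+x_2+x_3|\ge2^{\sigma(x_1,x_2)}\,.
\end{equation}
Define $F_1^k=F_1\mathbf 1_{\{\sigma<k\}}$ for $-\nu\le k<\nu$, and $F_1^k=0$ otherwise. By \eqref{eq far} and \eqref{eq Ks},
\begin{multline*}
\Big|\Lambda(F_1,F_2,F_3)-\int_0^\infty\Lambda_\triangle(K^s,F_1^{k(s)},F_2,F_3)\,\frac{ds}s\Big|\\
\le\int_{E_1\cap\{\sigma>-\infty\}}\int_0^{4^{\sigma+1}}\int_{|z|\ge2^\sigma}|K^s(z)|\,dz\,\frac{ds}s\,dx_1\,dx_2\le Cm_1\,,
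\end{multline*}
because the innermost integral is at most $C2^{-\sigma}\sqrt s$.

\emph{The main term.} Define $\mu_{i,s}$ by
\[
\widehat{\mu_{i,s}}(\xi)=(2\pi\mathrm i)^{-3}\,\widehat K(\xi/\sqrt s)\,\varphi(\xi)\,e^{6\pi^2|\xi|^2}\,\frac{\xi_i}{\xi_1^4+\dots+\xi_d^4}\,.
\]
By \eqref{eq cz} we have $|\mu_{i,s}(a)|\le C(1+|a|)^{-3d-1}$. Comparing Fourier transforms shows that $K^s(z)=\sum_i\int\mu_{i,s}(a)(\chi_{i,s}*\chi_{i,s}*\chi_{i,s})(z-\sqrt sa)\,da$. Thus
\begin{equation}\label{eq dec}
K^s(x_1+x_2+x_3)=\sum_{i=1}^d\int_{\R^d}\mu_{i,s}(a)\int_{\Sigma_{\sqrt sa}}\prod_{v=1}^3\chi_{i,s}(x_v-y_v)\,dy\,da\,.
\end{equation}

We apply Proposition \ref{prop model} with $m=m_1$ to the functions
\[
F^k=\frac{\gamma}{2\lambda b_2b_3}F_1^k\,,\qquad b_2F_2\,,\qquad b_3F_3\,.
\]
Condition \eqref{eq H1} is clear. Condition \eqref{eq H2} holds because the sets $\{\sigma<k\}$ increase with $k$, so that $\sum_k\|F_1^k-F_1^{k-1}\|_1\le2m_1$. Condition \eqref{eq H3} holds because $F_1^k$ vanishes on all heavy sets of side length $2^k$. Inserting \eqref{eq dec} and integrating in $a$, we bound the main term by $C\lambda R^\varepsilon m_1$.
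\end{proof}

\section{Matrix energies}\label{sec energy}

It suffices to prove Proposition \ref{prop model} for step functions. Indeed, restrict all functions to $[-2^j,2^j)^{2d}$ and average them over the dyadic cubes of side length $2^{-j}$. For large $j$ this preserves \eqref{eq H1}--\eqref{eq H3}. The new functions converge boundedly almost everywhere as $j\to\infty$, so Fatou's lemma applies to \eqref{eq model}.

\subsection{Weighted matrices}
From now on $\mathcal I$ is a finite collection of dyadic cubes of equal size in $\R^d$. A \emph{step function} is constant on each $I\times J$ with $I,J\in\mathcal I$, and zero elsewhere. We identify it with the matrix $F=(F_{IJ})$ of its values. We identify an integrable function $w$ on $\R^d$ with the diagonal matrix with entries $w(I)=\int_Iw$. For positive \emph{weights} $w,w'$ put
\[
F[w,w']=w^{1/2}Fw'^{1/2}\,.
\]
No constant will depend on $\mathcal I$.

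We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_\HS$ for the Hilbert-Schmidt norm. For a matrix $X=F[w,w']$ whose rows and columns carry the weights $w$ and $w'$, we also define
\[
\|X\|_{\max}=\max_{I,J}|F_{IJ}|\,,\qquad\|X\|_\row=\max_I\sum_J|F_{IJ}|\,w'(J)\,.
\]
Note that $F[w,w']\,F'[w',w'']=(Fw'F')[w,w'']$. Therefore $\|\cdot\|_\row$ is submultiplicative, and for $w=w'$ it equals $1$ on the identity and dominates the spectral radius. Further, $\|X^*\|_{\max}=\|X\|_{\max}$ and
\begin{equation}\label{eq norms}
\begin{gathered}
\|XY\|_{\max}\le\|X\|_\row\|Y\|_{\max}\,,\qquad\|XY\|_{\max}^2\le\|XX^*\|_{\max}\|Y^*Y\|_{\max}\,,\\
\|X\|_{\max}\le\|Y\|_{\max}\quad\text{if }0\le X\le Y\,.
\end{gathered}
\end{equation}
The second inequality is Cauchy-Schwarz. The third holds because a largest entry of a positive semidefinite matrix lies on the diagonal.

Put
\[
\psi(t)=\frac t{1+t}\,,\qquad\phi_q(t)=\int_0^t\psi(u)^q\,du\,,\qquad q=1,2,\dots\,.
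\]
We use two facts without further comment. Inversion reverses the order of positive definite matrices, so $0\le X\le Y$ implies $\psi(X)\le\psi(Y)$. And $\tr(Z^*XZY)$ is nonnegative and increasing in each of $X\ge0$ and $Y\ge0$.

\subsection{The energy inequality}
Fix $L\ge1$ and $1\le i\le d$. For $s>0$ and $y\in(\R^d)^3$ consider the weights
\begin{equation}\label{eq weights}
w_1=g_{Ls}(\cdot-y_1)\,,\qquad w_2=g_s(\cdot-y_2)\,,\qquad w_3=g_{Ls}(\cdot-y_3)\,,
\end{equation}
and the real diagonal matrix $N=w_2^{-1}\partial_{y_{2,i}}w_2$. Given step functions $F,F'$, put
\begin{equation}\label{eq AB}
A=F[w_1,w_2]\,,\qquad B=F'[w_2,w_3]\,,\qquad T=A^*A+BB^*\,,\qquad\Psi=\psi(T)\,.
\end{equation}
We abbreviate $\int_0^\infty\int_\Sigma(\cdots)\,dy\,ds$ by $\iint(\cdots)$.

\begin{lemma}\label{lem energy}
Let $q\ge1$.
\begin{enumerate}
\item[a)] We have $\iint\tr(N\Psi N\Psi^q)\le6q(\|F\|_2^2+\|F'\|_2^2)$.
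\item[b)] Let $F^k$ be step functions, only finitely many of them nonzero, and let $F=F^{k(s)}$ in \eqref{eq AB}. Then
\[
\iint\tr(N\Psi N\Psi^q)\le6q\|F'\|_2^2+4\sum_k\int_0^1\int_\Sigma\operatorname{Re}\tr\big(\dot A_k^*A_{k,\theta}\,\psi(T_{k,\theta})^q\big)\,dy\,d\theta\,.
\]
Here $A_{k,\theta}$ and $T_{k,\theta}$ are given by \eqref{eq AB} with $s=4^k$ and $F=(1-\theta)F^{k-1}+\theta F^k$, and $\dot A_k=\partial_\theta A_{k,\theta}$.
\end{enumerate}
\end{lemma}

Since $\int_\Sigma w_1(I)w_2(J)\,dy=|I||J|$, the terms in b) can be estimated by
\begin{equation}\label{eq jump}
\int_\Sigma|\tr(\dot A_k^*X)|\,dy\le\|F^k-F^{k-1}\|_1\sup_{y\in\Sigma}\|X\|_{\max}\,,
\end{equation}
which holds for any matrix $X=X(y)$ with weights $w_1,w_2$.

\begin{proof}[Proof of Lemma \ref{lem energy}]
Let first $F$ be fixed. Put $\Phi=\tr\phi_q(T)$ and $E(s)=\int_\Sigma\Phi\,dy$. Since $0\le\phi_q(t)\le t$,
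\begin{equation}\label{eq Ebound}
0\le E(s)\le\int_\Sigma\big(\|A\|_\HS^2+\|B\|_\HS^2\big)\,dy=\|F\|_2^2+\|F'\|_2^2\,.
\end{equation}
The function $\tr\phi_q$ is smooth near the positive semidefinite matrices and vanishes at $0$. The entries of $T$ and their derivatives have Gaussian decay on $\Sigma$, locally uniformly in $s$. So the same is true for $\Phi$, which justifies the differentiations and integrations by parts below.

\emph{The Hessian.} Let $G=(1+T)^{-1}$. The derivative of $\tr\phi_q$ at $T$ in a Hermitian direction $X$ is $\tr(\Psi^qX)$, and that of $\Psi$ is $GXG$. So the Hessian of $\tr\phi_q$ is
\[
\mathcal H_T(X,Y)=\sum_{j=0}^{q-1}\tr(\Psi^jGXG\Psi^{q-1-j}Y)\,.
\]
Writing this in an eigenbasis of $T$ shows that
\begin{equation}\label{eq hess}
0\le\mathcal H_T(X,X)\le q\tr(GXGX)\,.
\end{equation}

The matrix $T$ is the sum of a linear function of $w_1$ and a linear function of $w_3$. For $v=1,3$ put $X_{v,\alpha}=\partial_{y_{v,\alpha}}T$ and $\mathcal D_v=\sum_{\alpha=1}^d\mathcal H_T(X_{v,\alpha},X_{v,\alpha})$.

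For the dependence on $w_2$, consider the block row $S=(A^*\ \ B)$. We have $T=SS^*$, hence $\Phi=\tr\phi_q(S^*S)$. The matrix $S^*S$ is linear in $w_2$, and $\partial_{y_{2,i}}(S^*S)=S^*NS$. Put $\mathcal D_2=\sum_\alpha\mathcal H_{S^*S}(\partial_{y_{2,\alpha}}(S^*S),\partial_{y_{2,\alpha}}(S^*S))$. Using $S\psi(S^*S)^j(1+S^*S)^{-1}S^*=\Psi^{j+1}$ in the term $\alpha=i$, we get
\begin{equation}\label{eq D2}
\mathcal D_2\ge\sum_{j=1}^q\tr(N\Psi^jN\Psi^{q+1-j})\ge\tr(N\Psi N\Psi^q)\,.
\end{equation}

\emph{The heat flow.} The equation $2\partial_sg_s=\Delta g_s$ and the chain rule give
\[
2\partial_s\Phi=L(\Delta_{y_1}\Phi-\mathcal D_1)+(\Delta_{y_2}\Phi-\mathcal D_2)+L(\Delta_{y_3}\Phi-\mathcal D_3)\,.
\]
The vector fields $\partial_{y_{v,\alpha}}-\partial_{y_{v',\alpha}}$ are tangent to $\Sigma$, and $\partial_{y_{1,\alpha}}\partial_{y_{3,\alpha}}T=0$. Hence, for each $v$,
\[
\int_\Sigma\partial_{y_{v,\alpha}}^2\Phi\,dy=\int_\Sigma\partial_{y_{1,\alpha}}\partial_{y_{3,\alpha}}\Phi\,dy=\int_\Sigma\mathcal H_T(X_{1,\alpha},X_{3,\alpha})\,dy\,.
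\]
It follows that
\begin{equation}\label{eq heat}
-2E'(s)=\int_\Sigma\Big(L\mathcal D_1+\mathcal D_2+L\mathcal D_3-(2L+1)\sum_\alpha\mathcal H_T(X_{1,\alpha},X_{3,\alpha})\Big)\,dy\,.
\end{equation}
Since $(2L+1)^2\le4L(L+2)$, Cauchy-Schwarz bounds the subtracted term by $L\mathcal D_1+(L+2)\mathcal D_3$. Together with \eqref{eq hess} and $G\le G_B:=(1+BB^*)^{-1}$ this gives
\begin{equation}\label{eq diff}
\int_\Sigma\mathcal D_2\,dy\le-2E'(s)+2q\,e(s)\,,\qquad e(s):=\int_\Sigma\sum_\alpha\tr(G_BX_{3,\alpha}G_BX_{3,\alpha})\,dy\,.
\end{equation}
The function $e$ does not depend on $F$ or $q$. In the case $F=0$ and $q=1$ we have $X_{1,\alpha}=0$ and $\int_\Sigma\mathcal D_3\,dy=e(s)$, so \eqref{eq heat} gives $e\le-2E'$. By \eqref{eq Ebound} we conclude that $\int_0^\infty e(s)\,ds\le2\|F'\|_2^2$.

\emph{Conclusion.} Part a) follows by integrating \eqref{eq diff} and using \eqref{eq Ebound} and \eqref{eq D2}. For b), let $E_k$ be the energy with $F=F^k$. Integrate \eqref{eq diff} over $[4^k,4^{k+1}]$ and sum over $|k|\le k_0$, with $k_0$ so large that $F^k=0$ for $|k|\ge k_0$. We have
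\[
\sum_{|k|\le k_0}\big(E_k(4^k)-E_k(4^{k+1})\big)\le E_{-k_0}(4^{-k_0})+\sum_k\big(E_k(4^k)-E_{k-1}(4^k)\big)\,.
\]
The first term on the right is at most $\|F'\|_2^2$. For the others we use
\[
\partial_\theta\tr\phi_q(T_{k,\theta})=2\operatorname{Re}\tr\big(\dot A_k^*A_{k,\theta}\,\psi(T_{k,\theta})^q\big)\,.
\]
Letting $k_0\to\infty$ completes the proof.
\end{proof}

\section{A square function estimate}\label{sec sq}

In this section $F^k$ and $F_2$ are step functions satisfying the assumptions of Proposition~\ref{prop model}. With the weights \eqref{eq weights}, we let
\[
A=F^{k(s)}[w_1,w_2]\,,\qquad B=F_2[w_2,w_3]\,.
\]

\begin{proposition}\label{prop sq}
For every $\varepsilon>0$ we have, uniformly in $L\ge1$,
\[
\iint\|ANB\|_\HS^2\le CR^\varepsilon m\,.
\]
\end{proposition}

By \eqref{eq gamma}, \eqref{eq H2} and \eqref{eq H3},
\begin{equation}\label{eq schur}
\|A\|_{\max}\le R\,,\quad\|A\|_\row\le\frac{b_3}{2b_2}\,,\quad\|A^*\|_\row\le\frac{b_2}{2b_3}\,,\quad\|A\|^2\le\|A^*A\|_\row\le\frac14\,.
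\end{equation}
This holds for any two Gaussian weights of variance at least $4^{k(s)}$. It also holds for the matrices $A_{k,\theta}$ of Lemma \ref{lem energy}, since $F^k$ and $F^{k-1}$ both obey the first three bounds at $s=4^k$. By \eqref{eq H1},
\begin{equation}\label{eq Bbound}
\|BB^*\|_{\max}\le b_2^2\,,\qquad\|B\|\le\|B\|_\HS\le1\,.
\end{equation}
For $0\le u\le1$ and $0<\rho\le1$ put
\[
\Psi_u=\psi(uA^*A+\rho^{-2}BB^*)\,.
\]
In the next lemma, the large factor $R^2$ comes with a high power of $u$.

\begin{lemma}\label{lem high}
For all $q\ge1$ we have $\iint\tr(N\Psi_uN\Psi_u^q)\le Cm(\rho^{-2}+R^2u^q)$.
\end{lemma}

\begin{proof}
We claim that \eqref{eq schur} and \eqref{eq Bbound} imply
\begin{equation}\label{eq kernel}
\|A\Psi_u^q\|_{\max}\le Ru^q+2^qb_2b_3\rho^{-2}\,.
\end{equation}
Granting this, apply Lemma \ref{lem energy} b) to $\sqrt uF^k$ and $F_2/\rho$. By \eqref{eq jump}, \eqref{eq H2} and \eqref{eq kernel} for $A_{k,\theta}$, the sum over $k$ is at most
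\[
\frac{um}{b_2b_3}\big(Ru^q+2^qb_2b_3\rho^{-2}\big)\le m\big(R^2u^q+2^q\rho^{-2}\big)\,,
\]
and the lemma follows.

To prove \eqref{eq kernel}, put $P=\psi(uA^*A)$ and $G=1-P=(1+uA^*A)^{-1}$. By \eqref{eq schur} and the Neumann series, $\|G\|_\row\le4/3$ and $\|P\|_\row\le u$. Since $P$ is Hermitian, \eqref{eq norms} gives $\|AP^q\|_{\max}\le Ru^q$.

Let $Y=\Psi_u-P$, so that $0\le Y\le1$. By the resolvent identity,
\[
Y=GB(\rho^2+B^*GB)^{-1}B^*G\le\rho^{-2}GBB^*G\,.
\]
Hence $\|Y\|_{\max}\le2b_2^2\rho^{-2}$ by \eqref{eq norms} and \eqref{eq Bbound}. Expanding $(P+Y)^q$, we write $\Psi_u^q-P^q$ as a sum of fewer than $2^q$ products, each of the form $P^jY^{1/2}ZY^{1/2}P^{j'}$ with $\|Z\|\le1$. By \eqref{eq norms},
\[
\|P^jY^{1/2}ZY^{1/2}P^{j'}\|_{\max}\le\|Y^{1/2}ZY^{1/2}\|_{\max}\le\|Y\|_{\max}\,.
\]
Therefore $\|A(\Psi_u^q-P^q)\|_{\max}\le\|A\|_\row\,2^{q}\|Y\|_{\max}\le2^qb_2b_3\rho^{-2}$. This proves \eqref{eq kernel}.
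\end{proof}

\begin{proof}[Proof of Proposition \ref{prop sq}]
Fix an integer $q>2/\varepsilon$. For fixed $\rho$ consider $\Xi(u)=AN\Psi_u^q$. We want to estimate $\Xi(0)$, which Lemma \ref{lem high} does not control directly. We will extrapolate from positive values of $u$.

Since $\|A\|\le1$, we have $uA^*A\le2\psi(uA^*A)\le2\Psi_u$. Also $\Psi_u^{2q}\le\Psi_u^q$. So for $u>0$
\[
\|\Xi(u)\|_\HS^2=\tr(NA^*AN\Psi_u^{2q})\le\frac2u\tr(N\Psi_uN\Psi_u^q)\,.
\]
Put $\kappa=q^{-1}R^{-2/q}$. For $u=j\kappa$ with $1\le j\le q$ we have $R^2u^q\le1$, so Lemma \ref{lem high} gives
\begin{equation}\label{eq nodes}
\iint\|\Xi(j\kappa)\|_\HS^2\le CR^{2/q}m\rho^{-2}\,.
\end{equation}

Next we estimate the derivative $\Xi^{(q)}$. With $G_u=1-\Psi_u$ we have, for $j\ge1$,
\[
\partial_u^j\Psi_u=(-1)^{j+1}j!\,(G_uA^*A)^jG_u\,,\qquad G_uA^*A=A^*A-\Psi_uA^*A\,.
\]
By the Leibniz rule, $\partial_u^q(\Psi_u^q)=\Psi_uZ+A^*AZ'$ with $\|Z\|,\|Z'\|\le C$. Moreover $\Psi_u^2\le\Psi_1$ and $(A^*A)^2\le A^*A\le2\Psi_1$. Therefore
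\[
\sup_{0\le u\le1}\|\Xi^{(q)}(u)\|_\HS^2\le C\tr(NA^*AN\Psi_1)\,.
\]
By Lemma \ref{lem high} with exponent $1$ and $u=1$,
\begin{equation}\label{eq crude}
\iint\tr(NA^*AN\Psi_1)\le2\iint\tr(N\Psi_1N\Psi_1)\le Cm(\rho^{-2}+R^2)\,.
\end{equation}

Now we use the finite difference formula
\[
\sum_{j=0}^q(-1)^{q-j}\binom qj\Xi(j\kappa)=\int_{[0,\kappa]^q}\Xi^{(q)}(u_1+\dots+u_q)\,du\,.
\]
We solve it for $\Xi(0)$ and apply \eqref{eq nodes}, \eqref{eq crude} and $\kappa^{2q}\le R^{-4}$. This yields
\begin{equation}\label{eq level}
\iint\tr\big(NA^*AN\,\psi(\rho^{-2}BB^*)^{2q}\big)=\iint\|\Xi(0)\|_\HS^2\le CR^{2/q}m\rho^{-2}\,.
\end{equation}

It remains to sum over $\rho$. Let $\rho_0$ be the largest power of $2$ with $\rho_0\le1/R$. For $0\le t\le1$,
\[
t\le2\rho_0^2\,\psi(t/\rho_0^2)+4^{q+1}\sum_{\rho_0\le\rho\le1}\rho^2\psi(t/\rho^2)^{2q}\,,
\]
where $\rho$ runs over powers of $2$. Indeed, the first term suffices if $t\le\rho_0^2$, and otherwise $\rho^2\le t\le4\rho^2$ for one such $\rho$. We apply this inequality to $BB^*$ in $\|ANB\|_\HS^2=\tr(NA^*AN\,BB^*)$. By \eqref{eq crude} with $\rho=\rho_0$, and since $\Psi_0\le\Psi_1$, the first term contributes at most $Cm$. By \eqref{eq level}, the sum contributes at most $CR^{2/q}m\log R\le CR^\varepsilon m$.
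\end{proof}

\section{The cyclic trace: Proof of Proposition \ref{prop model}}\label{sec model}

Fix $a$ and $i$, and let all functions be step functions. For $s>0$ and $y\in\Sigma_{\sqrt sa}$ consider the diagonal matrices
\[
W_v=g_{2s}(\cdot-y_v)\,,\qquad\chi_v=\chi_{i,s}(\cdot-y_v)\,,\qquad h_v=W_v^{-1}\chi_v\,.
\]
Since $|\chi_{i,s}|\le Cg_{2s}$, we have $\|h_v\|\le C$. Let $\tau$ be the largest power of $2$ with $\tau\le R^{-2}$, and put
\[
M_1=\tau F^{k(s)}[W_1,W_2]\,,\qquad M_2=F_2[W_2,W_3]\,,\qquad M_3=F_3[W_3,W_1]\,.
\]
As in \eqref{eq schur} and \eqref{eq Bbound}, $\|M_1\|\le\tau$ and $\|M_2\|,\|M_3\|\le1$. Write
\[
\langle f\rangle=\int_0^\infty\int_{\Sigma_{\sqrt sa}}f\,dy\,\frac{ds}s\,.
\]
Then the left side of \eqref{eq model} equals $\tau^{-1}\langle|\tr(h_1M_1h_2M_2h_3M_3)|\rangle$. With indices modulo $3$, define
\[
\Theta_v(\rho)=\tr\big(h_v\,\psi(\rho^{-2}M_{v-1}^*M_{v-1})\,h_v\,\psi(\rho^{-2}M_vM_v^*)\big)\,.
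\]
This is a nonnegative, nonincreasing function of $\rho>0$.

\begin{lemma}\label{lem trace}
With the last sum running over powers of $2$,
\begin{multline*}
|\tr(h_1M_1h_2M_2h_3M_3)|\le C\sum_{v=1}^3\int_0^\tau\rho^2\Theta_v(\rho)\,d\rho\\
+C\big(\|M_1h_2M_2\|_\HS+\|M_3h_1M_1\|_\HS\big)\sum_{\tau<\rho\le1}\rho\,\Theta_3(\rho)^{1/2}\,.
\end{multline*}
\end{lemma}

\begin{proof}
For $\rho\in2^\Z$ let $M_v^\rho$ be the part of the singular value decomposition of $M_v$ with singular values in $(\rho/2,\rho]$. Expand the trace into these parts. Group the terms according to the largest level $\rho$ that occurs and the first index $v$ at which it occurs. For each pair $(\rho,v)$ this gives one term
\[
\tr\big(h_{v-1}M'_{v-1}h_vM'_vh_{v+1}M'_{v+1}\big)\,,
\]
where $M'_v=M_v^\rho$ and $M'_{v\pm1}$ is the part of $M_{v\pm1}$ with singular values at most $\rho$, or at most $\rho/2$. We have $M_v'=M_v'ZM_v'$, where the pseudoinverse $Z$ has norm at most $2/\rho$. So the term is bounded by
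\begin{equation}\label{eq term}
C\rho^{-1}\|M'_{v-1}h_vM'_v\|_\HS\,\|M'_vh_{v+1}M'_{v+1}\|_\HS\,.
\end{equation}
For each $j$, the matrix $M_j'^*M_j'$ is dominated both by $M_j^*M_j$ and by $2\rho^2\psi(\rho^{-2}M_j^*M_j)$, and similarly for $M_j'M_j'^*$. Hence
\[
\|M'_{j-1}h_jM'_j\|_\HS\le\min\big(\|M_{j-1}h_jM_j\|_\HS,\ 2\rho^2\Theta_j(\rho)^{1/2}\big)\,.
\]
If $\rho\le\tau$, we use the second bound for both factors in \eqref{eq term}, together with $\rho^3\Theta_j(\rho)\le C\int_{\rho/2}^\rho r^2\Theta_j(r)\,dr$. If $\rho>\tau$, then the term vanishes unless $v\in\{2,3\}$ and $\rho\le1$. In that case one factor in \eqref{eq term} contains $h_3$. We use the second bound for this factor and the first bound for the other.
\end{proof}

To apply Sections \ref{sec energy} and \ref{sec sq} we have to change the weights. Let $L=4+|a|^2$, and let $w_v$ and $N$ be as in \eqref{eq weights} at the point $(y_1-\sqrt sa,y_2,y_3)\in\Sigma$. Then $\chi_2=-\sqrt s\,w_2N$. Since $|x+\sqrt sa|^2/(2Ls)\le|x|^2/(4s)+1$, we have
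\begin{equation}\label{eq dom}
W_1\le\Gamma w_1\,,\qquad w_2\le\Gamma W_2\,,\qquad W_3\le\Gamma w_3\,,\qquad\text{where }\Gamma=C(1+|a|)^d\,.
\end{equation}

\begin{lemma}\label{lem weights}
Let $F,F'$ be step functions, let $M=F[W_1,W_2]$ and $M'=F'[W_2,W_3]$, and let $A,B,\Psi$ be as in \eqref{eq AB}. Then
\begin{gather*}
\|Mh_2M'\|_\HS^2\le\Gamma^2s\,\|ANB\|_\HS^2\,,\\
\tr\big(h_2\,\psi(M^*M)\,h_2\,\psi(M'M'^*)\big)\le\Gamma^2s\,\tr(N\Psi N\Psi)\,.
\end{gather*}
\end{lemma}

\begin{proof}
Let $Z=F\chi_2F'$. We have $\psi(M^*M)=W_2^{1/2}F^*(W_1^{-1}+FW_2F^*)^{-1}FW_2^{1/2}$, and there is an analogous formula for $\psi(M'M'^*)$. So the two left sides equal
\[
\tr(Z^*W_1ZW_3)\qquad\text{and}\qquad\tr\big(Z^*(W_1^{-1}+FW_2F^*)^{-1}Z\,(W_3^{-1}+F'^*W_2F')^{-1}\big)\,.
\]
By \eqref{eq dom}, each is at most $\Gamma^2$ times the same expression with $w_v$ in place of $W_v$ and with $Z$ unchanged. These expressions equal $s\|ANB\|_\HS^2$ and $s\tr(N\psi(A^*A)N\psi(BB^*))$. Finally, $\psi(A^*A)\le\Psi$ and $\psi(BB^*)\le\Psi$.
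\end{proof}

\begin{proof}[Proof of Proposition \ref{prop model}]
We estimate the quantities in Lemma \ref{lem trace} one vertex at a time.

\emph{Vertex $3$.} Relabel the vertices cyclically, and apply Lemma \ref{lem weights} and Lemma \ref{lem energy}~a) to $F_2/\rho$ and $F_3/\rho$. This gives, for all $\rho>0$,
\begin{equation}\label{eq v3}
\langle\Theta_3(\rho)\rangle\le C\Gamma^2m\rho^{-2}\,.
\end{equation}

\emph{Vertex $2$.} By Lemma \ref{lem weights} and Proposition \ref{prop sq},
\begin{equation}\label{eq v2high}
\langle\|M_1h_2M_2\|_\HS^2\rangle\le C\Gamma^2\tau^2R^\varepsilon m\,.
\end{equation}
For $\Theta_2$, apply Lemma \ref{lem weights} and Lemma \ref{lem energy} b) with $q=1$ to $\tau F^k/\rho$ and $F_2/\rho$. If $A_{k,\theta}$, $\dot A_k$ and $T_{k,\theta}$ are formed from $\tau F^k$ and $F_2$, then the result is
\[
\Gamma^{-2}\rho^2\langle\Theta_2(\rho)\rangle\le6m+4\sum_k\int_0^1\int_\Sigma\operatorname{Re}\tr\big(\dot A_k^*A_{k,\theta}\,\psi(\rho^{-2}T_{k,\theta})\big)\,dy\,d\theta\,.
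\]
We integrate this over $0<\rho<\tau$ before taking absolute values. Then $\psi(\rho^{-2}T_{k,\theta})$ is replaced by $f(T_{k,\theta})$, where
\[
0\le f(t)=\int_0^\tau\frac t{t+\rho^2}\,d\rho\le\frac\pi2\sqrt t\,.
\]
We have $\|A_{k,\theta}A_{k,\theta}^*\|_{\max}\le\tau^2R^2$ and $\|T_{k,\theta}\|_{\max}\le\tau^2R^2+1\le2$. So \eqref{eq norms} gives
\[
\|A_{k,\theta}f(T_{k,\theta})\|_{\max}\le\frac\pi2\|A_{k,\theta}A_{k,\theta}^*\|_{\max}^{1/2}\|T_{k,\theta}\|_{\max}^{1/2}\le3\tau R\,.
\]
By \eqref{eq H2}, the functions $\tau F^k$ have total variation at most $\tau Rm$ in $L^1$. With \eqref{eq jump} and $\tau R^2\le1$ we obtain
\begin{equation}\label{eq v2low}
\int_0^\tau\rho^2\langle\Theta_2(\rho)\rangle\,d\rho\le\Gamma^2\big(6\tau m+12\tau^2R^2m\big)\le18\,\Gamma^2\tau m\,.
\end{equation}

\emph{Vertex $1$.} Replace $(F^k,F_2,F_3)$ by the adjoint matrices $((F^k)^*,F_3^*,F_2^*)$, and interchange $b_2$ with $b_3$ and $y_1$ with $y_2$. This preserves the assumptions and exchanges the vertices $1$ and $2$. Thus \eqref{eq v2high} also holds for $\|M_3h_1M_1\|_\HS^2$, and \eqref{eq v2low} also holds for $\Theta_1$.

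We insert these estimates into Lemma \ref{lem trace}. Its last sum has at most $C\log R$ terms, and to each of them we apply the Cauchy-Schwarz inequality for $\langle\cdot\rangle$, followed by \eqref{eq v3} and \eqref{eq v2high}. We find that
\[
\tau^{-1}\langle|\tr(h_1M_1h_2M_2h_3M_3)|\rangle\le C\Gamma^2m\big(1+R^{\varepsilon/2}\log R\big)\le C(1+|a|)^{2d}R^\varepsilon m\,.
\]
This is \eqref{eq model}. The proofs of Theorems \ref{thm tri}, \ref{thm uniform} and \ref{thm char} are complete.
\end{proof}

\end{document}
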